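\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bk}{\Bbbk}
\newcommand{\cO}{\mathcal O}
\newcommand{\G}{\mathcal G}
\newcommand{\Ub}{\overline U}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mod}{Mod}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Higher-order homological stability over the integers}
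\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $E_2$-algebra of finite type satisfying the standard connectivity estimate has homological stability of all orders with integer coefficients. That is, it has a sequence of higher stabilization maps whose stable ranges have slopes tending to $1$. Randal-Williams proved such a theorem over fields of positive characteristic. Our maps are natural for operadic modules. They are first constructed rationally, using formality of the little discs operad, and the sequence is then extended at finitely many primes. As applications, we obtain integral stability of all orders for general linear groups with polynomial coefficients and for mapping class groups with polynomial symplectic coefficients, and we show that the periods of higher stability modulo $p$ can be chosen independently of $p$.
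\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Higher-order homological stability}

A sequence of groups $G_0\to G_1\to\cdots$ is homologically stable if the relative groups $H_d(G_n,G_{n-1})$ vanish for $d$ small compared to $n$. Beyond this range, the relative groups may stabilize in their turn. For mapping class groups, $H_d(\Mod_{g,1},\Mod_{g-1,1};\Z)$ vanishes for $d<\frac23g$, and Galatius--Kupers--Randal-Williams \cite{GKRW2} constructed maps
\[H_{d-2}(\Mod_{g-3,1},\Mod_{g-4,1};\Z)\longrightarrow H_d(\Mod_{g,1},\Mod_{g-1,1};\Z)\]
which are isomorphisms in a range of slope $\frac34$. This is called \emph{secondary stability}. Miller--Patzt--Petersen \cite[Theorem B]{MPP} showed that, for groups with highly connected splitting complexes, secondary stability with constant coefficients implies secondary stability with polynomial coefficients. Their theorem takes the secondary stabilization map, and its stable range, as a hypothesis.

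It is natural to ask whether such maps always exist, and whether the pattern continues. One would like a map $\alpha_1$, then a self-map $\alpha_2$ of the cone of $\alpha_1$, then a self-map $\alpha_3$ of the cone of $\alpha_2$, and so on, with cones that are acyclic in larger and larger ranges. Randal-Williams \cite[Theorem A]{RW} proved that this always happens over a field of characteristic $p>0$. His maps are produced by passing to $p^k$th powers, so they depend on $p$, and the method does not apply over $\Q$ or $\Z$. The purpose of this paper is to construct such maps over $\Z$.

\subsection{Stability of all orders with integer coefficients}

We work with chain complexes $X=\bigoplus_{n\in\Z}X_n$ carrying an additional grading called \emph{rank}, and write $H_{n,d}(X)=H_d(X_n)$. Tensor products are derived. The main example is $R=\bigoplus_nC_*(G_n;\Z)$, which is an $E_2$-algebra when the groups $G_n$ form a braided monoidal groupoid.

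\begin{definition}
An $E_2$-algebra $R$ over $\Z$ is \emph{standard} if
\begin{enumerate}
\item $R_0\simeq\Z$ and $R_n\simeq0$ for $n<0$,
\item $H_{n,d}(\Z\otimes_R\Z)=0$ for $d<n$, and
\item $H_{n,n}(\Z\otimes_R\Z)$ is finitely generated for each $n$.
\end{enumerate}
\end{definition}

Condition (2) is the standard connectivity estimate of \cite{GKRW1}. An \emph{$E_2$-module} over $R$ is a module in the operadic sense: it is a complex $M$ with the structure of a square-zero extension of $E_2$-algebras on $R\oplus M$. The algebra $R$ is an example. We always assume that $M_n\simeq 0$ for $n\ll0$.

A \emph{sequence of stabilization maps} for $R$ gives maps
\[\alpha_i\colon\Sigma^{n_i,d_i}M/(\alpha_1,\dots,\alpha_{i-1})\longrightarrow M/(\alpha_1,\dots,\alpha_{i-1})\]
that are natural in the $E_2$-module $M$. Here $\Sigma^{n_i,d_i}$ shifts rank by $n_i>0$ and homological degree by $d_i$, and $M/(\alpha_1,\dots,\alpha_i)$ is the cone of $\alpha_i$. See Definition \ref{def:ST} for details. The condition $n_i>0$ excludes cheap ways of killing homology, such as taking the cone of an integer. In particular, $R/(\alpha_1,\dots,\alpha_i)$ is always $\Z$ in rank $0$.

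\begin{atheorem}\label{thmA}
Let $R$ be a standard $E_2$-algebra over $\Z$. There is a finite or infinite sequence of stabilization maps $\alpha_1,\alpha_2,\dots$ with $0\le d_i<n_i$ that has the following property. For every $0<\lambda<1$ there are constants $k$ and $c$ such that, if $M$ is an $E_2$-module with $H_{n,d}(\Z\otimes_RM)=0$ for $d<\lambda n-e$, then
\[H_{n,d}\big(M/(\alpha_1,\dots,\alpha_k)\big)=0\quad\text{for }d<\lambda n-c-e.\]
This applies in particular to $M=R$, with $e=0$.
\end{atheorem}

Equivalently, $\alpha_k$ induces a surjection on integral homology for $d<\lambda n-c-e$ and an isomorphism for $d<\lambda n-c-e-1$. No theorem of this generality can be expected for $\lambda\ge1$; see the remarks following \cite[Theorem A]{RW}.

\subsection{Stability away from finitely many primes}

After inverting finitely many primes, we can say which bidegrees are needed.

\begin{atheorem}\label{thmB}
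Let $R$ be a standard $E_2$-algebra over $\Z$ and let $w\ge1$ be odd. There are stabilization maps $\alpha_1,\dots,\alpha_k$ with bidegrees in the set
\[\{(1,0),\ (3,2),\ (5,4),\ \dots,\ (w,w-1)\},\]
an integer $N\ge1$, and a constant $c$ such that
\[N\cdot H_{n,d}\big(R/(\alpha_1,\dots,\alpha_k)\big)=0\quad\text{for }d<\tfrac{w+1}{w+2}\,n-c.\]
\end{atheorem}

A bidegree may occur several times. For example, away from finitely many primes, maps of bidegrees $(1,0)$ and $(3,2)$ always give a stable range of slope $\frac45$. These are the two bidegrees that appear for mapping class groups.

\subsection{Stability with polynomial coefficients}

We use the language of stability groupoids $\G=(G_n)_n$ and polynomial $U\G$-modules from \cite{MPP}, which we recall in Section \ref{sec:app}. We call a $U\G$-module $A$ \emph{local} if the double braiding of $m$ and $n$ acts trivially on the image of $A_n\to A_{m+n}$ for all $m$ and $n$. Every $U\G$-module is local if $\G$ is symmetric. In general, every module pulled back from a symmetric stability groupoid is local. Write $R_A=\bigoplus_nC_*(G_n;A_n)$.

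\begin{atheorem}\label{thmC}
Let $\G$ be a braided stability groupoid that satisfies the standard connectivity assumption, and suppose each $H_d(G_n;\Z)$ is finitely generated. There is a sequence of stabilization maps $\alpha_1,\alpha_2,\dots$, depending only on $\G$, with the following property. For every $0<\lambda<1$ there are $k$ and $c$ such that, for every local $U\G$-module $A$ of polynomial degree $\le r$ in ranks $>s$ with $r\geq 0$,
\[H_{n,d}\big(R_A/(\alpha_1,\dots,\alpha_k)\big)=0\quad\text{for }d<\lambda\big(n-\max(r,s)\big)-c.\]
\end{atheorem}

In contrast to \cite[Theorem B]{MPP}, no stability theorem for constant coefficients is assumed, and the conclusion holds in all orders.

\subsection{Applications}

\mbox{}\smallskip

\noindent\textbf{General linear groups and mapping class groups:}

\begin{corollary}\label{cor:groups}
The conclusion of Theorem \ref{thmC} holds for the groups $\GL_n(\Z)$ with arbitrary polynomial coefficients. It also holds for the groups $\Mod_{g,1}$ with polynomial coefficients pulled back from $\Sp_{2g}(\Z)$.
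\end{corollary}

\noindent\textbf{Uniformity in the prime:}

\begin{corollary}\label{cor:uniform}
Let $R$ be standard and $\lambda<1$. There is one finite sequence of stabilization maps and one constant $c$ such that $H_{n,d}(R/(\alpha_1,\dots,\alpha_k);\bk)=0$ for $d<\lambda n-c$ and every abelian group $\bk$. In particular, the periods and the stable range with $\F_p$-coefficients can be chosen independently of $p$.
\end{corollary}

\noindent\textbf{Integral Smith--Toda complexes:}

\begin{corollary}\label{cor:E3}
Let $R$ be an $E_3$-algebra over $\Z$ that is standard as an $E_2$-algebra. Then the maps $\alpha_i$ defining $R/(\alpha_1,\dots,\alpha_k)$ in Theorems \ref{thmA} and \ref{thmB} are maps of right $R$-modules.
\end{corollary}

\begin{remark}\label{rem:limits}
Theorem \ref{thmA} is weaker than the positive characteristic theorem of \cite{RW} in two respects.

First, the maps of \cite{RW} are non-nilpotent and have non-decreasing slopes, and ours need not have these properties. Non-nilpotence cannot be required in general, by a rational example of Burklund recorded in \cite{RW}.

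Second, the maps of \cite{RW} act on all $R$-modules, whereas ours act on $E_2$-modules, so they may involve Browder brackets with the input. For $E_3$-algebras this makes no difference, by Corollary \ref{cor:E3}. We do not know whether $R$-linear maps exist over $\Q$ for every standard $E_2$-algebra. This is why Theorem \ref{thmC} assumes locality, which excludes the generic Burau representation.
\end{remark}

\subsection{Outline of the paper}

In Section \ref{sec:prelim}, we filter $R$ so that its associated graded is a free $E_2$-algebra, and we describe its enveloping algebra $U$. In Section \ref{sec:rat}, we construct rational stabilization maps. Formality gives a commutative algebra $B$ that maps to $U\otimes\Q$. The generators of $B$ that we need to kill are usually not cycles, and none of their powers need be. We place them in a finite triangular matrix and kill all of its entries of even degree. In Section \ref{sec:int}, we clear denominators and show that the homology left below the line is killed by a single integer. We then remove this torsion one prime at a time. This last step adapts the argument of \cite{RW}, which is itself modeled on the periodicity theorem of Hopkins--Smith \cite{HS}. The applications are proved in Section \ref{sec:app}.

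\section{Operadic and algebraic preliminaries}\label{sec:prelim}

Throughout Sections \ref{sec:prelim}--\ref{sec:int}, $R$ is a standard $E_2$-algebra and $0<\lambda<1$. The material of this section is largely standard; see \cite{CLM,GKRW1}.

\subsection{Gradings and filtrations}

Signs, and the words \emph{even} and \emph{odd}, refer to homological degree unless we speak of ranks. The \emph{slope} of a bidegree $(n,d)$ with $n>0$ is $d/n$. Filtrations are increasing, exhaustive, and bounded below. An associated graded object has \emph{tridegrees} $(n,d,f)$, where $f$ is the filtration.

\begin{definition}
A complex $X$ has a \emph{torsion line} of slope $\lambda$ if there are $N\ge1$ and $c$ such that $N\cdot H_{n,d}(X)=0$ for all $d<\lambda n-c$. It has a \emph{vanishing line} of slope $\lambda$ if we can take $N=1$.
\end{definition}

Both properties are preserved by shifts, cones, and retracts. A vanishing line for $\gr X$ gives one for $X$.

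\subsection{Cell models}

Let $\cO$ be the chain operad of little $2$-discs, without nullary operations. We write augmented $E_2$-algebras as $\Z\oplus\bar R$ with $\bar R$ an $\cO$-algebra. We write $T(-)$ for the tensor algebra.

\begin{lemma}\label{lem:cells}
The algebra $R$ is equivalent to a cell algebra $(\Z\oplus\cO(V),\partial)$, where $V$ has a basis of cells of bidegrees $(n,d)$ with $n\ge1$ and $d\ge n-1$. For each $n$, finitely many cells have bidegree $(n,n-1)$. This algebra has a non-negative multiplicative filtration whose associated graded is the free algebra $F=\Z\oplus\cO(V)$, with zero differential on $V$.
\end{lemma}

\begin{proof}
We attach cells in order of rank, and within one rank in order of degree. We give each cell a positive filtration larger than the filtration of its boundary, which ensures the last claim.

Suppose that $R'\to R$ has been built from cells $V'$ of rank $<n$, and is an equivalence in ranks $<n$. Let $C$ be the cone of $R'_n\to R_n$. In rank $n$, the reduced bar constructions of $R'$ and $R$ differ only in the terms of length one. So there is a cofiber sequence
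\[(\Z\otimes_{R'}\Z)_n\longrightarrow(\Z\otimes_R\Z)_n\longrightarrow\Sigma C.\]
The bar construction of a free $E_2$-algebra is the free $E_1$-algebra on the suspended generators. Hence the first term has associated graded $T(\Sigma V')_n$, and has no homology in degrees $<n$. Therefore $H_{n,d+1}(\Z\otimes_R\Z)$ surjects onto $H_d(C)$ for $d\le n-1$. It follows that $C$ is equivalent to a free complex in degrees $\ge n-1$ that has finite rank in degree $n-1$. We attach its basis as the cells of rank $n$.
\end{proof}

From now on, $R$ denotes this filtered model.

\subsection{The enveloping algebra}

Let $U$ be the enveloping algebra of $R$; see \cite{Fresse}. It is the part of the coproduct of $R$ with $\cO(\Z m)$ that is linear in a new generator $m$ of bidegree $(0,0)$, and its product is substitution for $m$. It is a filtered dg algebra, and its left modules are the $E_2$-modules over $R$. Multiplication on one side gives a filtered map of $E_1$-algebras $R\to U$. Restriction along this map sends an $E_2$-module to its underlying $R$-module. The associated graded $\Ub=\gr U$ is the enveloping algebra of $F$.

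The Browder bracket has tridegree $(0,1,0)$. Fix a Hall basis of iterated brackets of cells, and call its elements \emph{basic words}. A \emph{Lie word} is a basic word, or a bracket $[\ell,\ell]$ with $\ell$ an even basic word. Lie words are integral classes. They satisfy $d\ge n-1$, with equality exactly when all their letters satisfy $d=n-1$. In this case we call them \emph{diagonal}. Each rank contains finitely many diagonal words.

\begin{theorem}[F.~Cohen {\cite[Part III]{CLM}}; see also {\cite[Section 16]{GKRW1}}]\label{thm:cohen}
Let $\xi$ be the top operation modulo $p$, which sends tridegree $(n,d,f)$ to $(pn,pd+p-1,pf)$, and let $\beta$ be the Bockstein.
\begin{enumerate}
\item $H(F;\Q)$ is the free graded-commutative algebra on the Lie words.
\item For $p$ odd, $H(F;\F_p)$ is the free graded-commutative algebra on the Lie words and the classes $\xi^jy$ and $\beta\xi^jy$, where $j\ge1$ and $y$ is an odd Lie word.
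\item $H(F;\F_2)$ is the polynomial algebra on the classes $\xi^j\ell$, where $j\ge0$ and $\ell$ is a basic word. Moreover, $\beta\xi y=|y|\,y^2+[y,\beta y]$.
\end{enumerate}
\end{theorem}

All these generators satisfy $d\ge n-2$. Those with $d<n$ arise from diagonal words. This has two consequences.
\begin{itemize}
\item For each $p$, only finitely many generators have slope $<\lambda$.
\item For $p>2/(1-\lambda)$, every generator of slope $<\lambda$ is a Lie word.
\end{itemize}

\begin{lemma}\label{lem:HU}
Let $\bk$ be $\Z$ or a prime field.
\begin{enumerate}
\item $H(\Ub;\bk)$ is free, both as a left and as a right $H(F;\bk)$-module, on the words in the operators $\ad(v)=[v,-]$ for cells $v$. These words satisfy $d\ge n$.
\item If $v$ is a polynomial generator of $H(F;\F_p)$, then $v^p$ is even and central in $H(\Ub;\F_p)$.
\item The $p$-primary torsion of $H(\Ub;\Z)$ is killed by $p$. The module $(H(\Ub;\Z)/\mathrm{torsion})\otimes\F_p$ is free over the polynomial ring on the even Lie words, acting on the left.
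\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:cohen} to $V\oplus\Z m$. The generators that are linear in $m$ are Lie words, and they span the same space as the words in the $\ad(v)$ applied to $m$. This gives left freeness over prime fields. The commutator of $\ad(v)$ with $a\in H(F)$ is $\pm[v,a]$, so right freeness follows by filtering by word length. The two multiplication maps from $F\otimes T(\Sigma V)$ to $\Ub$ are thus equivalences over every prime field, and hence over $\Z$. This proves (1). Since $[u,-]$ is a derivation, $v^p$ commutes with every $\ad(u)$, which proves (2).

By (1), it suffices to prove (3) for $F$. For $p$ odd, the Bockstein homology of $H(F;\F_p)$ is free graded-commutative on the Lie words. For $p=2$, brackets with squares vanish, so by induction $\beta\xi^{j+1}\ell=|\xi^j\ell|(\xi^j\ell)^2$. The Bockstein homology therefore has a tensor factor $\Lambda(\ell)$ for each odd basic word and a factor $\F_2[\ell]\otimes\Lambda(\xi\ell)$ for each even one. In both cases it has the same finite dimension as $H(F;\Q)$ in each multidegree in the cells. So the Bockstein spectral sequence collapses at its second page, and (3) follows.
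\end{proof}

\subsection{Stabilization maps}

A dg module is \emph{finite} if it is free on a finite ordered basis and the boundary of each basis element lies in the span of the earlier ones. In the filtered and trigraded settings, the basis elements have tridegrees.

\begin{definition}\label{def:ST}
Let $K$ be a finite right module over a dg algebra. A \emph{tower} on $K$ is a sequence $K=K_0,K_1,\dots$ in which $K_i$ is the cone of a module map $\alpha_i\colon\Sigma^{n_i,d_i}K_{i-1}\to K_{i-1}$ with $n_i>0$. In a \emph{filtered tower}, $\alpha_i$ is a filtered map after a shift of filtration. A \emph{sequence of stabilization maps} for $R$ is a tower on the right $U$-module $U$. For an $E_2$-module $M$, we put
\[M/(\alpha_1,\dots,\alpha_i)=K_i\otimes_UM.\]
\end{definition}

The next lemma reduces our theorems to statements about the modules $K_i$.

\begin{lemma}\label{lem:transfer}
Let $K$ be a right $U$-module with $H_{n,d}(K)=0$ for $d<\lambda n-c$. Let $M$ be an $E_2$-module with $H_{n,d}(\Z\otimes_RM)=0$ for $d<\lambda n-e$. Then $H_{n,d}(K\otimes_UM)=0$ for $d<\lambda n-c-e$.
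\end{lemma}

\begin{proof}
By induction on rank, $M$ is equivalent to a cellular left $R$-module whose cells satisfy $d\ge\lambda n-e$. So $-\otimes_RM$ lowers a vanishing line by at most $e$. By Lemma \ref{lem:HU}, $\Z\otimes_RU$ has associated graded $T(\Sigma V)$, so in the same way $-\otimes_RU$ preserves a vanishing line. Now $K\otimes_UM$ is the realization of the simplicial object
\[[q]\longmapsto K\otimes_RU^{\otimes_Rq}\otimes_RM,\]
and every term vanishes in the stated range.
\end{proof}

\section{Rational stabilization maps}\label{sec:rat}

In this section, we construct the maps of Theorem \ref{thmB} over $\Q$, keeping track of filtrations. We write $\Lambda(-)$ for a free graded-commutative $\Q$-algebra.

\subsection{Via formality}

\begin{proposition}\label{prop:B}
There are a filtered commutative dg algebra $B$ and a map of filtered dg algebras $B\to U'$ with the following properties.
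\begin{enumerate}
\item $B$ is free graded-commutative on the Lie words, and its differential strictly lowers filtration.
\item $U'$ is connected to $U\otimes\Q$ by a zig-zag of filtered quasi-isomorphisms of dg algebras.
\item The map $\gr B\to H(\gr U')$ is the natural map $H(F;\Q)\to H(\Ub;\Q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Tamarkin's theorem \cite{Tam}, there are quasi-isomorphisms of dg operads
\[\cO\otimes\Q\longleftarrow\mathcal P\longrightarrow\mathrm{Ger},\]
where $\mathrm{Ger}=H_*(\cO;\Q)$ is the Gerstenhaber operad, and we may assume that they induce the identity on homology.

We lift $R\otimes\Q$ to a filtered cell algebra over $\mathcal P$, one cell at a time. At each stage the comparison map is a filtered quasi-isomorphism, because its associated graded is a map of free algebras induced by $\mathcal P\to\cO\otimes\Q$. So the boundary of the next cell lifts to a cycle, up to the boundary of a chain whose filtration is lower than that of the cell. We attach the new cell along this cycle and correct its image by that chain.

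Extending scalars along $\mathcal P\to\mathrm{Ger}$ now gives a filtered dg Gerstenhaber algebra $(\Q\oplus\mathrm{Ger}(V),\partial)$. Let $B$ be its underlying commutative algebra, and let $U'$ be its enveloping algebra as a Gerstenhaber algebra. Multiplication defines $B\to U'$. The three enveloping algebras are quasi-isomorphic on associated gradeds, which gives (2). Properties (1) and (3) hold because $\mathrm{Ger}$ has zero differential.
\end{proof}

\begin{remark}
We do not claim that $B$ is equivalent to $R\otimes\Q$ as an associative algebra. The inclusion of the little intervals operad into the little $2$-discs operad is not formal \cite{TW}. This is the reason for working with $U$.
\end{remark}

\subsection{Via triangular matrices}

Fix $w\ge1$. We first show that the diagonal words occur in the differential of a finite $B$-module.

\begin{lemma}\label{lem:matrix}
There is a finite filtered $B$-module with a basis $(e_j)$ of tridegrees $(n_j,n_j,f_j)$, where $0\le n_j\le w$, and differential
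\[\partial e_j=\sum_{n_i<n_j}a_{ij}e_i,\]
such that every diagonal word of rank $\le w$ is the class in $\gr_{f_j-f_i}B$ of some entry $a_{ij}$.
\end{lemma}

\begin{proof}
List the diagonal words of rank $\le w$ as $z_1,\dots,z_m$, in order of non-decreasing rank. Let $I_k\subset B$ be the ideal $(z_1,\dots,z_k)$. The element $\partial z_k$ has $n-d=2$, while each generator of $B$ has $n-d\le1$. Thus each monomial of $\partial z_k$ has at least two diagonal factors, and these have smaller rank than $z_k$. So $\partial z_k\in I_{k-1}$, and each $I_k$ is a dg ideal.

We construct filtered commutative dg algebras $T_k=B\otimes\Lambda(s_1,\dots,s_k)$ such that $\partial s_k=z_k$ modulo lower filtration, and such that $s_i\mapsto0$ defines a dg map $T_k\to B/I_k$. Here $s_k$ has the rank and filtration of $z_k$. Any such map is a filtered quasi-isomorphism, since its associated graded is a Koszul resolution in characteristic zero. Suppose $T_{k-1}$ has been constructed. Then $\partial z_k$ is a cycle in the kernel of $T_{k-1}\to B/I_{k-1}$, and it has lower filtration than $z_k$. Hence $\partial z_k=\partial\eta$, where $\eta$ lies in this kernel and has lower filtration than $z_k$. Put $\partial s_k=z_k-\eta$.

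Let $(e_j)$ be the monomials in the $s_i$ of rank $\le w$. There are finitely many, they have $d=n$, and they span a dg $B$-submodule of $T_m$. The entry $a_{ij}$ has bidegree $(n_j-n_i,n_j-n_i-1)$, so it vanishes unless $n_i<n_j$. Finally, the coefficient of $1$ in $\partial s_k$ is $z_k$ modulo lower filtration.
\end{proof}

The algebra $T_m$ is not finite over $B$, since killing an odd generator requires a polynomial variable. The matrix $(a_{ij})$ lets us kill even elements only. The following construction is the Koszul dual of a familiar fact: induction from the even part of a finite-dimensional Lie superalgebra preserves finite-dimensionality \cite{Kac}.

\begin{proposition}\label{prop:Q}
There is a filtered tower of $B$-modules $B=Q_0,Q_1,\dots,Q_q=Q$ with the following properties.
\begin{enumerate}
\item Each map in the tower has bidegree $(n,n-1)$, with $n\le w$ an odd integer.
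\item $Q$ is a filtered commutative dg $B$-algebra.
\item Every even diagonal word of rank $\le w$ is nilpotent in $H(\gr Q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
With the indices of Lemma \ref{lem:matrix}, let $C=\Lambda(c_{ij}:n_i<n_j)$, where $c_{ij}$ has tridegree
\[(n_j-n_i,\ n_j-n_i-1,\ f_j-f_i).\]
Give $C$ the differential $\partial c_{ij}=\sum_l\pm c_{lj}c_{il}$ for which $\partial e_j=\sum_i c_{ij}e_i$ squares to zero. This is the Chevalley--Eilenberg algebra of a Lie superalgebra of strictly triangular matrices. The assignment $c_{ij}\mapsto a_{ij}$ is a filtered dg algebra map $C\to B$.

A generator of $C$ has even degree exactly when it has odd rank. List these generators as $y_1,\dots,y_q$, in order of non-decreasing rank. Each term of $\partial y_k$ is a product of two generators whose ranks add up to an odd number. One of the two is therefore $y_l$ for some $l<k$. So each ideal $(y_1,\dots,y_k)$ is a dg ideal, and $y_k$ is a cycle and a non-zero-divisor in $C/(y_1,\dots,y_{k-1})$.

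We construct trigraded dg algebras $C_k=C\otimes\Lambda(t_1,\dots,t_k)$, with $t_i$ odd, such that $t_i\mapsto 0$ gives a quasi-isomorphism $C_k\to C/(y_1,\dots,y_k)$. Given $C_{k-1}$, the kernel of its quasi-isomorphism is acyclic and contains $\partial y_k$. So we may choose
\[\eta_k\in(y_1,\dots,y_{k-1},t_1,\dots,t_{k-1})\quad\text{with}\quad\partial\eta_k=\partial y_k,\]
and put $\partial t_k=y_k-\eta_k$. Then $C_k$ is the cone of multiplication by the cycle $y_k-\eta_k$ on $C_{k-1}$. It is quasi-isomorphic to the cone of $y_k$ on $C/(y_1,\dots,y_{k-1})$, as required.

Put $Q_k=B\otimes_CC_k$. Then (1) and (2) hold. Let $\bar y_k\in\gr B$ be the image of $y_k$. In $\gr Q$ we have
\[\partial t_k=\bar y_k-\sum_{l<k}b_l\bar y_l-u\]
for some $b_l\in\gr B$ and some $u$ in the ideal $(t_1,\dots,t_q)$. Every element of $\gr B$ is a cycle, so $u$ is a cycle. It is nilpotent because the $t_i$ are odd. By induction on $k$, each $\bar y_k$ is nilpotent in $H(\gr Q)$. By Lemma \ref{lem:matrix}, the $\bar y_k$ include all even diagonal words of rank $\le w$.
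\end{proof}

\section{Integral stabilization maps}\label{sec:int}

In this section, we prove Theorems \ref{thmA} and \ref{thmB}. If $K$ is a finite module, then the complex of maps out of $K$ commutes with $-\otimes\Q$. So every map $K\otimes\Q\to K'\otimes\Q$ has a nonzero multiple that is defined over $\Z$, up to homotopy. Passing to a nonzero multiple does not change the rational cone. Thus every tower on $K\otimes\Q$ lifts to a tower on $K$. We call this \emph{clearing denominators}. It applies to filtered $U$-modules and to trigraded $\Ub$-modules.

\subsection{Bounding the torsion}

A rational vanishing line does not by itself bound the torsion below that line. We obtain a bound by comparing with a Koszul complex over the free algebra.

Let $x_1,\dots,x_r$ be the even Lie words of slope $<\lambda$, and fix $a\ge1$. Take the Koszul complex of $x_1^a,\dots,x_r^a$ over $\gr B$, regarded as a tower. Extend scalars to $\gr U'\simeq\Ub\otimes\Q$ and clear denominators. This gives a tower $\Ub=P_0,\dots,P_r=P$ of right $\Ub$-modules with maps $\varphi_j$. Let $1\in H(P_j)$ denote the image of the unit. Rationally, $\varphi_j(1)=1\cdot m_jx_j^a$ for a nonzero integer $m_j$. We replace each $\varphi_j$ by a further multiple as we construct it, so that this equation holds integrally.

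\begin{lemma}\label{lem:P}
The module $P$ has a torsion line of slope $\lambda$.
\end{lemma}

\begin{proof}
The map $\varphi_j$ is right linear, so $\varphi_j(1\cdot h)=1\cdot m_jx_j^ah$ for $h\in H(\Ub)$, with any coefficients.

Let $\bk$ be $\Q$, or $\F_p$ for a prime $p>2/(1-\lambda)$ not dividing $m_1\cdots m_r$. By Lemma \ref{lem:HU}, the $x_j^a$ form a regular sequence for left multiplication on $H(\Ub;\bk)$. By induction on $j$,
\[H(P_j;\bk)\cong H(\Ub;\bk)\Big/\sum_{i\le j}x_i^aH(\Ub;\bk).\]
For $j=r$, this is spanned by products of generators of slope $\ge\lambda$ with one of finitely many monomials in the Lie words of slope $<\lambda$. These monomials do not depend on $\bk$. So $H_{n,d}(P;\bk)=0$ for $d<\lambda n-c$, with $c$ independent of $\bk$. Consequently, for $d<\lambda n-c-1$, the groups $H_{n,d}(P;\Z)$ are torsion and involve only the finitely many remaining primes.

Fix one of the remaining primes $p$ and localize at $p$. Let $\bar H=H(\Ub)/\mathrm{torsion}$ and $\bar H_j=\bar H/\sum_{i\le j}x_i^a\bar H$. By Lemma \ref{lem:HU}(3), the $x_j^a$ form a regular sequence on $\bar H/p$. Since $\bar H$ is finitely generated in each multidegree in the cells, $x_j^a$ acts injectively on $\bar H_{j-1}$, and $\bar H_j$ is torsion-free.

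Now work modulo the Serre class of graded groups killed by some power of $p$. There $m_j$ is invertible, and $H(\Ub)\cong\bar H$ by Lemma \ref{lem:HU}(3). The same induction as above shows that $h\mapsto1\cdot h$ induces an isomorphism $\bar H_j\cong H(P_j)$ modulo this class. The group $\bar H_r$ vanishes for $d<\lambda n-c$, since it is torsion-free and vanishes rationally there. So one power of $p$ kills $H(P)_{(p)}$ throughout this range.
\end{proof}

Call a finite filtered right $U$-module $K$ \emph{rationally induced} if $K\otimes\Q$ corresponds, under Proposition \ref{prop:B}(2), to $D\otimes_BU'$ for a finite filtered $B$-module $D$. The module $U$ is rationally induced.

\begin{proposition}\label{prop:generic}
Let $K$ be rationally induced. There is a finite filtered tower on $K$ whose last term $K'$ is rationally induced and such that $\gr K'$ has a torsion line of slope $\lambda$. Its maps have bidegrees $(n,n-1)$, where $n$ is an odd integer less than $1/(1-\lambda)$.
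\end{proposition}

\begin{proof}
Let $w$ be the largest odd integer less than $1/(1-\lambda)$. Then $x_1,\dots,x_r$ are the even diagonal words of rank $\le w$. Apply $D\otimes_B-\otimes_BU'$ to the tower of Proposition \ref{prop:Q} and clear denominators. The last term $K'$ is rationally induced from $D\otimes_BQ$.

Choose $a$ so that every $x_j^a$ is a boundary in $\gr Q$, and let $\mathrm{Kos}$ be the Koszul complex of $x_1^a,\dots,x_r^a$ over $\gr B$. Since $\gr Q$ is a commutative dg algebra, $\gr Q\otimes_{\gr B}\mathrm{Kos}$ is isomorphic to the tensor product of $\gr Q$ with an exterior algebra. Hence $\gr(D\otimes_BQ)$ is a retract of its tensor product with $\mathrm{Kos}$. That tensor product is a finite iterated extension of shifts of $\mathrm{Kos}$.

Extending scalars and clearing denominators in the attaching maps, we find a finite iterated extension $Y$ of shifts of $P$ such that $\gr K'\otimes\Q$ is a retract of $Y\otimes\Q$. Clearing denominators once more, a nonzero multiple of the identity of $\gr K'$ factors through $Y$ up to homotopy. The claim follows from Lemma \ref{lem:P}.
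\end{proof}

\subsection{Removing the torsion}

\begin{proposition}\label{prop:prime}
Let $K$ be a finite filtered right $U$-module such that $\gr K$ has a torsion line of slope $\lambda$, and let $p$ be a prime. There is a finite filtered tower on $K$ with last term $K'$ such that $\gr K'\otimes\F_p$ has a vanishing line of slope $\lambda$. Its maps have slopes in $[0,\lambda)$, and are rationally null-homotopic as filtered maps.
\end{proposition}

Let $v_1,\dots,v_m$ be the polynomial generators of $H(F;\F_p)$ of slope $<\lambda$. Order them so that the pairs $(d/n,f/n)$ are lexicographically non-decreasing. We say that a finite trigraded $\Ub$-module $X$ has \emph{type $j$} if some power of each of $v_1,\dots,v_j$ annihilates $H(X;\F_p)$.

\begin{lemma}\label{lem:support}
Suppose $X$ has type $j$. There is a finite set $S\subset\Z^3$ such that every tridegree in which $H(X;\F_p)$ or $H(\End_{\Ub}X;\F_p)$ is nonzero is a sum of
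\begin{itemize}
\item one element of $S$,
\item tridegrees of $v_{j+1},\dots,v_m$, with repetitions allowed, and
\item tridegrees $(n,d,f)$ with $n\ge1$, $d\ge\lambda n$, and $f\ge0$.
\end{itemize}
In particular, if $X$ has type $m$, then $X\otimes\F_p$ has a vanishing line of slope $\lambda$.
\end{lemma}

\begin{proof}
The complex $\End_{\Ub}X$ is a finite iterated extension of shifts of $X$, so it suffices to treat $X$. Since $F\otimes\F_p$ is an $E_2$-algebra, each of its homology classes $v$ acts by a natural endomorphism on its right modules $Y$. Write $Y/v$ for the cone. If $v$ annihilates $H(Y)$, then $H(Y)$ injects into $H(Y/v)$. Also, any class that acts nilpotently on $H(Y)$ acts nilpotently on $H(Y/v)$. So for suitable exponents $a_i$, the group $H(X;\F_p)$ injects into the homology of
\[(X\otimes\F_p)/(v_1^{a_1},\dots,v_j^{a_j}).\]
This is a finite iterated extension of shifts of $(\Ub\otimes\F_p)/(v_1^{a_1},\dots,v_j^{a_j})$. By Theorem \ref{thm:cohen} and Lemma \ref{lem:HU}(1), the homology of the latter is spanned by monomials in which $v_1,\dots,v_j$ have bounded exponents. The same is true of the finitely many exterior generators of slope $<\lambda$. All other factors are of the second or third kind.
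\end{proof}

We will use the following observation twice. In a multiplicative spectral sequence of $\F_p$-algebras, if $z$ is even and central on one page, then $z^p$ is a cycle there and is central on the next page.

\begin{lemma}\label{lem:central}
Let $X$ be a finite trigraded $\Ub$-module, and let $v$ be one of the $v_j$. For some $a\ge1$ there is an even central class $\theta\in H(\End_{\Ub}X;\F_p)$, with the tridegree of $v^a$, such that $\theta-v^a$ acts nilpotently on $H(X;\F_p)$.
\end{lemma}

\begin{proof}
The ordered basis of $X$ identifies $\End_{\Ub}X$ with a matrix algebra. Filter it by distance from the diagonal. This gives a multiplicative spectral sequence with finitely many pages, whose first page is a matrix algebra over $H(\Ub;\F_p)$. The scalar matrix $v^p$ is central by Lemma \ref{lem:HU}(2), so one of its powers survives to a class $\theta_0$. Taking the commutator with $\theta_0$ strictly shifts the finite filtration, so $\ad(\theta_0)$ is nilpotent. Since $\ad(\theta_0^{p^k})=\ad(\theta_0)^{p^k}$, some power $\theta$ of $\theta_0$ is central. It acts as $v^a$ on the associated graded of $H(X;\F_p)$ for the finite filtration given by the basis.
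\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:prime}]
Torsion lines are preserved by cones. By Lemma \ref{lem:support} and induction, it therefore suffices to assume that $X=\gr K$ has type $j-1$, and to find a suitable self-map of $K$ whose cone has associated graded of type $j$.

Let $(n_0,d_0,f_0)$ be the tridegree of $v_j$, and put $\mu=d_0/n_0<\lambda$. Let $\mathcal E=\End_UK$. This is a filtered dg algebra with associated graded $E=\End_{\Ub}X$. The complex $E$ has a torsion line, so a single integer kills its homology in a region
\[\Omega=\{(n,d):d<\lambda n-c\}.\]
Let $Y$ be the $p$-primary part of $H(E;\Z)$ in bidegrees belonging to $\Omega$, and choose $b\ge1$ with $p^bY=0$. Since $\mu<\lambda$, the region $\Omega$ is preserved by adding $(n_0,d_0)$. It contains $(tn_0,td_0)$ and $(tn_0,td_0-1)$ for all large $t$.

\smallskip\noindent\emph{Step 1: lifting to $\Z$.} Let $\theta$ be given by Lemma \ref{lem:central} for $v_j$. In the Bockstein spectral sequence of $E$, the class $\theta^{p^k}$ survives the first $k$ differentials. So its integral Bockstein is divisible by $p^k$. For large $k$, this Bockstein lies in $p^kY=0$. Thus a power of $\theta$ lifts to an integral class with bidegree in $\Omega$. Its $p$-primary component $\tilde\theta\in Y$ is again a lift.

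\smallskip\noindent\emph{Step 2: commuting with $Y$.} Multiplication by $\tilde\theta$ on either side preserves $Y$. For $y\in Y$, the commutator $[\tilde\theta,y]$ vanishes modulo $p$, so it lies in $pY$. Hence $\ad(\tilde\theta)^b$ vanishes on $Y$, and
\[\tilde\theta^{\,t}y-y\tilde\theta^{\,t}=\sum_{i=1}^{b-1}\binom ti\ad(\tilde\theta)^i(y)\,\tilde\theta^{\,t-i}.\]
If $t$ is a large power of $p$, all these binomial coefficients are divisible by $p^b$. After replacing $\tilde\theta$ by a power, we may assume that it commutes with $Y$.

\smallskip\noindent\emph{Step 3: surviving any fixed number of pages.} Consider the multiplicative spectral sequence of the filtered algebra $\mathcal E$. Its first page is $H(E;\Z)$, and its $r$th differential $\partial_r$ has tridegree $(0,-1,-r)$. Suppose that a power $z$ of $\tilde\theta$ survives to the $r$th page. Then $\partial_rz$ is $p$-primary torsion with bidegree in $\Omega$, so it is represented by an element of $Y$. By Step 2,
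\[\partial_r(z^{p^b})=p^bz^{p^b-1}\partial_rz=0.\]
So for every $r$, some power of $\tilde\theta$ survives the first $r$ differentials.

\smallskip\noindent\emph{Step 4: only finitely many pages matter.} Suppose a power of $\tilde\theta$, of tridegree $t(n_0,d_0,f_0)$, supports a nonzero $\partial_r$. Then $Y$ is nonzero in tridegree
\[\tau=(tn_0,\ td_0-1,\ tf_0-r).\]
Since $Y$ has finite exponent, $H(E;\F_p)$ is nonzero there too. Write $\tau$ as a sum as in Lemma \ref{lem:support}, applied with type $j-1$. Call a summand \emph{critical} if it is the tridegree of some $v_l$ of slope $\mu$ with $l\ge j$.

The linear function $d-\mu n$ takes the value $-1$ on $\tau$. It is bounded on $S$ and vanishes on the critical summands. On the remaining summands it is at least $\varepsilon n$, for a fixed $\varepsilon>0$. So the remaining summands have total rank bounded independently of $t$.

The linear function $f-(f_0/n_0)n$ takes the value $-r$ on $\tau$. It is bounded on $S$. By our choice of order, it is non-negative on the critical summands. On the remaining summands it is at least $-(f_0/n_0)n$. Therefore $r$ is bounded independently of $t$.

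\smallskip\noindent\emph{Step 5: conclusion.} By Steps 3 and 4, a power of $\tilde\theta$ is a permanent cycle. The filtration of $\mathcal E$ is bounded below, so this power is the class of $\gr\alpha$ for a filtered self-map $\alpha$ of $K$ of slope $\mu$. The bidegree of $\alpha$ lies in $\Omega$, where every filtration step of $\mathcal E$ is rationally acyclic. So $\alpha$ is rationally null-homotopic as a filtered map.

On $H(X;\F_p)$, the map $\gr\alpha$ commutes with $v_j$ and differs from a power of $v_j$ by a nilpotent operator. Hence $v_1,\dots,v_j$ act nilpotently on its kernel and on its cokernel. Thus the cone of $\gr\alpha$ has type $j$.
\end{proof}

\subsection{Proofs of Theorems \ref{thmA} and \ref{thmB}}

The following is a more precise version of Theorem \ref{thmA}.

\begin{theorem}\label{thm:precise}
Let $K$ be rationally induced. The tower of Proposition \ref{prop:generic} can be extended by finitely many maps, which are rationally null-homotopic and have slopes in $[0,\lambda)$, so that its last term $K''$ is rationally induced and has a vanishing line of slope $\lambda$.
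\end{theorem}

\begin{proof}
Let $K'$ be the last term of that tower, and let $N$ kill $H(\gr K')$ below a line of slope $\lambda$. Apply Proposition \ref{prop:prime} successively to the primes dividing $N$, and call the result $K''$. Below some line of slope $\lambda$, the homology of $\gr K''$ is killed by a power of $N$, and its homology with $\F_p$-coefficients vanishes for every $p\mid N$. Hence $\gr K''$ has a vanishing line of slope $\lambda$, and so does $K''$. The new maps are rationally null-homotopic as filtered maps, so $K''\otimes\Q$ is a finite sum of shifts of $K'\otimes\Q$. Thus $K''$ is rationally induced.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Start with $K=U$ and apply Theorem \ref{thm:precise} successively with $\lambda=\frac12,\frac23,\frac34,\dots$. For every $\lambda<1$, some term $K_k$ of the resulting tower has a vanishing line of slope $\lambda$. Lemma \ref{lem:transfer} completes the proof.
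\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Apply Proposition \ref{prop:generic} to $K=U$ with $\lambda=\frac{w+1}{w+2}$. Its maps have the stated bidegrees. Let $K'$ be its last term, and extend the tower to $K''$ as in Theorem \ref{thm:precise}. Since $K'\otimes\Q$ is a retract of $K''\otimes\Q$, some positive multiple $N$ of the identity of $K'$ factors through $K''$ up to homotopy. By Lemma \ref{lem:transfer}, $K''\otimes_UR$ has a vanishing line of slope $\lambda$. So $N$ kills the homology of $K'\otimes_UR$ below that line.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Polynomial coefficients}

We recall what we need from \cite[Section 2]{MPP}. A braided stability groupoid $\G$ is in particular a braided monoidal groupoid with objects $0,1,2,\dots$, automorphism groups $G_n$, and $G_0$ trivial. Functors from $\G$ to abelian groups form a braided monoidal category under the induction product. The constant functor $\underline\Z$ is a commutative algebra in this category, and a $U\G$-module is a left $\underline\Z$-module. The \emph{standard connectivity assumption} says that $\mathrm{Tor}^{\underline\Z}_d(\Z,\Z)_n=0$ for $d\ne n$.

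A $U\G$-module $A$ has a natural map to its shift $n\mapsto A_{n+1}$. It has \emph{polynomial degree $\le r$ in ranks $>s$} if this map is injective in ranks $>s$ and its cokernel has polynomial degree $\le r-1$ in ranks $>s-1$. Negative degree in ranks $>s$ means that $A_n=0$ for $n>s$.

Put $R=\bigoplus_nC_*(G_n;\Z)$. We use the following result.

\begin{theorem}[Miller--Patzt--Petersen {\cite[Sections 3.2 and 4.2]{MPP}}]\label{thm:MPP}
Suppose $\G$ satisfies the standard connectivity assumption, and $A$ has polynomial degree $\le r$ in ranks $>s$. Then $H_{n,d}(\Z\otimes_RR_A)=0$ for $n>d+\max(r,s)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thmC}]
The complex $(\Z\otimes_R\Z)_n$ is the homotopy $G_n$-orbits of a complex computing $\mathrm{Tor}^{\underline\Z}_*(\Z,\Z)_n$. So it has no homology in degrees $<n$. Its homology is finitely generated in each degree by the bar spectral sequence. Thus $R$ is standard.

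Let $b$ denote the braiding and $\nu$ the left action of $\underline\Z$ on $A$. With the right action $\nu b^{-1}$, the module $A$ is a bimodule, so $\underline\Z\oplus A$ is a square-zero algebra. This algebra is commutative exactly when $\nu b^2=\nu$, which is the definition of locality. A commutative algebra in this category is a lax braided monoidal functor on $\G$. Taking homotopy orbits in each rank therefore makes $R\oplus R_A$ a square-zero extension of $E_2$-algebras. So $R_A$ is an $E_2$-module, and its underlying $R$-module is the usual one.

The complex $\Z\otimes_RR_A$ has no homology in negative degrees. By Theorem \ref{thm:MPP}, its homology thus vanishes for $d<\lambda(n-\max(r,s))$. Now apply Theorem \ref{thmA} with $e=\lambda\max(r,s)$.
\end{proof}

\subsection{General linear groups and mapping class groups}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
Both families have finitely generated homology. The standard connectivity assumption was proved for $\GL_n(\Z)$ by Charney \cite[Theorem 1.1]{Charney}, and for $\Mod_{g,1}$ by Galatius--Kupers--Randal-Williams \cite[Theorem 3.4]{GKRW2}. The groupoids of general linear groups and of symplectic groups are symmetric. The action on first homology is a braided functor from mapping class groups to symplectic groups, so it sends double braidings to the identity. The stated coefficient systems are therefore local, and Theorem \ref{thmC} applies.
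\end{proof}

\subsection{Uniformity in the prime}

\begin{proof}[Proof of Corollary \ref{cor:uniform}]
The $E_2$-module $M=R\otimes\bk$ has $\Z\otimes_RM\simeq\bk$, in bidegree $(0,0)$. Apply Theorem \ref{thmA} with $e=0$.
\end{proof}

\subsection{Integral Smith--Toda complexes}

\begin{proof}[Proof of Corollary \ref{cor:E3}]
By Dunn additivity \cite[Section 5.1.2]{HA}, $R$ is an associative algebra in $E_2$-algebras. Right multiplication for this associative structure makes $R$ a right $R$-module in $E_2$-algebras under $R$, and hence a $(U,R)$-bimodule. Applying $-\otimes_UR$ to a tower on $U$ thus gives a tower of right $R$-modules on $R$. By definition, its terms are the complexes $R/(\alpha_1,\dots,\alpha_i)$.
\end{proof}

\end{document}
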